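# Weil–Petersson volumes for arbitrary cone angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Weil–Petersson volume of the moduli space of hyperbolic cone surfaces for all admissible cone angles, including angles larger than $2\pi$. More generally, we give a finite graph sum for the cohomology class of every power of the Weil–Petersson form. We also prove that Sauvaget's flat volumes, defined as limits of intersection numbers on spaces of $k$-differentials, exist for all angles and equal the Weil–Petersson volumes.

## 1. Introduction

Write $M=\mathcal M_{g,n}$ and $\overline M=\overline{\mathcal M}_{g,n}$, regarded as orbifolds of dimension $D=3g-3+n\ge1$. Put
$$\Delta=\Big\{a\in\mathbb R_{\ge0}^n:\ |a|=\sum a_i<2g-2+n\Big\}.$$
For $a\in\Delta$, each $(X,x_1,\dots,x_n)\in M$ has a unique conformal hyperbolic metric with cone angle $2\pi a_i$ at $x_i$, where $a_i=0$ means a cusp [He].

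Let $X^\circ=X\setminus\{x_i\}$. Differentiating the holonomy sends tangent vectors of $M$ to classes in $H^1(X^\circ,\mathfrak{su}(1,1))$ that have compactly supported representatives $\alpha,\alpha'$. The *Weil–Petersson form* $\omega(a)$ is Goldman's pairing $2\int\operatorname{tr}(\alpha\wedge\alpha')$ [Go]. The volume, taken with the complex orientation, is
$$V^{WP}_{g,n}(a)=\frac1{D!}\int_M\Big(\frac{\omega(a)}{4\pi^2}\Big)^D .$$

### Previous results

Define the Mirzakhani polynomial
$$P_{g,n}(a)=\int_{\overline M}\exp\Big(-\tfrac12\kappa_1+\tfrac12\sum a_i^2\psi_i\Big).$$
If all $a_i<1/2$, then $V^{WP}_{g,n}=(-1)^DP_{g,n}$, by work of Wolpert, Mirzakhani, Tan–Wong–Zhang and Do–Norbury [W1, Mi, TWZ, DN]. Anagnostou and Norbury [AN] extended this to $a_i+a_j<1$.

The best result so far covers all $a\in[0,1)^n$. There $\omega(a)$ is Kähler (Schumacher–Trapani [ST]), and Anagnostou, Mullane and Norbury [AMN] computed the volume on Hassett's compactifications. See also Eberhardt–Turiaci [ET].

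Beyond $2\pi$ the Petersson integral diverges, and $\omega(a)$ need not be positive. To our knowledge, even convergence of the volume integral was not known in general.

Sauvaget [Sa] proposed a substitute. Let $\mathcal V_{k,m}\to M$ be the bundle with fibre $H^0(X,\omega_{\log}^k(-\sum m_ix_i))$, and let $r$ be its rank. Take the closure of the bundle of lines $\mathbb P\mathcal V_{k,m}$ in $\mathbb P(\pi_*\omega_{\log}^k)$ over $\overline M$. Let $s_j(k,m)\in H^{2j}(\overline M)$ be the pushforward of $c_1(\mathcal O(1))^{r-1+j}$ from this closure. For $m=\lceil ka\rceil$, his *flat volume* is
$$(-1)^D\lim_{k\to\infty}k^{-2D}\int_{\overline M}s_D(k,m).$$
He proved that $k^{-2j}s_j$ converges when $a_n\le2$ and all other $a_i<1/2$, and announced the general case [Sa, Claim 1.3, Theorem 1.4]. He conjectured that the limit represents $(-\omega(a)/4\pi^2)^j/j!$. Equality of the two volumes is Problem 2.4(1) in the 2026 survey of Chen and Mullane [CM].

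### New results

Let $\Gamma$ be a stable graph with edge set $E$ and gluing map $\iota_\Gamma$. For a vertex $v$ of genus $g_v$ and valence $n_v$, put
$$\delta_v(a)=2g_v-2+n_v-\sum_{i\text{ at }v}a_i .$$
For $b\in\mathbb R_{\ge0}^E$, let $\chi_\Gamma(a,b)=1$ if
$$\sum_{v\in S}\delta_v(a)+\sum_{e\in\partial S}b_e\ge0\quad\text{for every set }S\text{ of vertices},\tag{1}$$
and let $\chi_\Gamma(a,b)=0$ otherwise. Here $\partial S$ is the set of edges joining $S$ to its complement. Writing $\Gamma/T$ for the contraction of the edges in $T$, set
$$w_\Gamma(a,b)=\sum_{T\subset E}(-1)^{|T|}\chi_{\Gamma/T}(a,b|_{E\setminus T}).$$
If some $b_e\ge|a|$, the terms cancel in pairs. So $w_\Gamma$ has compact support in $b$.

**Theorem A.** *For every $a\in\Delta$, the form $\omega(a)$ has type $(1,1)$ and satisfies $\omega(a)\le\omega(0)$. Each power $\omega(a)^j$ is integrable and defines a closed current on $\overline M$. The classes of these currents are given by*
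$$\Big[\exp\Big(-\frac{\omega(a)}{4\pi^2}\Big)\Big]=e^{-\frac12\kappa_1+\frac12\sum a_i^2\psi_i}\sum_\Gamma\frac{\iota_{\Gamma*}}{|\operatorname{Aut}\Gamma|}\int_{\mathbb R_{\ge0}^E}w_\Gamma(a,b)\prod_{e}e^{\frac12b_e^2(\psi_e+\psi_e')}\,b_e\,db_e,\tag{2}$$
*where $\psi_e,\psi_e'$ belong to the two branches of the node $e$. In particular,*
$$V^{WP}_{g,n}(a)=(-1)^D\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\int_{\mathbb R_{\ge0}^E}w_\Gamma(a,b)\prod_vP_{g_v,n_v}(a_v,b_v)\prod_eb_e\,db_e,\tag{3}$$
*where $(a_v,b_v)$ lists the labels of the legs and half-edges at $v$. These classes and volumes are continuous piecewise polynomial functions of $a$ with rational coefficients.*

**Theorem B.** *Let $a\in\Delta$, and let $m=m(k)\in\mathbb Z_{\ge0}^n$ satisfy $m/k\to a$. Then for every $j$,*
$$\lim_{k\to\infty}k^{-2j}s_j(k,m)=\frac1{j!}\Big[\Big(-\frac{\omega(a)}{4\pi^2}\Big)^j\Big].$$
*Hence Sauvaget's flat volume exists and equals $V^{WP}_{g,n}(a)$ on all of $\Delta$.*

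This solves [CM, Problem 2.4(1)] and proves the cohomological form of Sauvaget's conjecture. We do not address its stronger form, which concerns convergence of currents.

For example, (3) gives
$$V^{WP}_{0,5}(0,0,0,0,x)=\begin{cases}(x^2-1)(x^2-5)/8,&0\le x\le1,\\ (x-1)(2-x)(x^2-2x-1)/2,&1\le x\le2,\\ (x-1)(x-2)(x-3)^2/2,&2\le x<3.\end{cases}$$

### Outline

Takhtajan and Zograf [TZ] found that each orbifold point contributes a *positive* $(1,1)$-form on moduli space, their elliptic metric. It is a curvature form of the cotangent line at that point. Its potential is the logarithm of the *leading coefficient* of the hyperbolic metric there. Up to a positive factor, one can view it as $-\partial\omega(a)/\partial a_i$.

Both features have parallels in our argument for arbitrary angles.

First, the total contribution $\omega(0)-\omega(a)$ of the cone points stays semipositive even when $\omega(a)$ is indefinite (§2). Because of this, a rough estimate of its potential (§3) determines all intersection numbers (§§4–5).

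Second, we filter $k$-differentials by their leading coefficients at the cone points. The resulting twisted powers of the cotangent lines resemble the elliptic forms, and they add up to the same contribution (§6).

Throughout, $dd^c=\frac i{2\pi}\partial\bar\partial$, and $\pi_*$ is pushforward along the universal curve.

## 2. Positivity of the cone contribution

Consider a local family with parameter $s$, and write the hyperbolic metric as $e^{\varphi(z,s)}|dz|^2$. Then $\varphi_{z\bar z}=e^\varphi/2$. The area form is $dA=e^\varphi d^2z$, where $d^2z$ is Lebesgue measure. Near a marked section $\{z=0\}$ we use cylinder coordinates $y=-\log|z|$ and $\vartheta=\arg z$. The model metric is $a_i^2(dy^2+d\vartheta^2)/\sinh^2(a_iy)$, read as $y^{-2}(dy^2+d\vartheta^2)$ when $a_i=0$.

**Lemma 1.** *The metric is smooth on the punctured family. Near $x_i$ it is the pullback of the model by a smooth function $\zeta(z,s)$ that is holomorphic in $z$ and has a simple zero at $z=0$.*

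*Proof.* For a single surface the normal form is known [FSX]. Trivialize the family smoothly, preserving $z$ near the marked points. Choose a smooth family of conformal metrics $\hat g_s$ such that $\hat g_0$ is the hyperbolic metric and $\hat g_s=\hat g_0$ outside a compact set $K\subset X^\circ$. We must solve $\Delta_sf=\operatorname{curv}(\hat g_s)+e^{2f}$ with $f$ bounded.

Let $\mathcal B_0$ be the Banach space of bounded continuous functions on $X^\circ$ that are $C^{0,1/2}$ on a fixed compact neighbourhood of $K$. Let $\mathcal B_2$ consist of the bounded $f$ with $\Delta_0f\in\mathcal B_0$, with the graph norm. By Schauder estimates, the equation is given by a map $\mathcal B_2\to\mathcal B_0$ that is smooth in $(s,f)$.

Its linearization at $(0,0)$ is $\Delta_0-2$. This operator is onto, by exhaustion with constant barriers. It is injective because the square of a bounded solution is bounded and subharmonic on $X^\circ$, hence constant. The implicit function theorem and elliptic regularity give smoothness.

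So near $x_i$ we can choose a developing map $\mathsf d_s$ that is smooth in $s$. If $a_i>0$, the image of $x_i$ is smooth in $s$. Indeed, it is the fixed point of the local holonomy when $a_i\notin\mathbb Z$, and it is given by Cauchy's formula otherwise. Move it to the centre of the disc and put $\zeta=\mathsf d_s^{1/a_i}$. If $a_i=0$, conjugate the holonomy smoothly to the unit translation and put $\zeta=e^{2\pi i\mathsf d_s}$. Cauchy's formula gives smoothness of $\zeta$ at $z=0$. ∎

Thus $u_i=\varphi-(a_i-1)\log|z|^2$ has the form $h_1+G(y+h_2)$. Here $h_1,h_2$ are smooth in $(z,s)$, and $G(y)$ is $-2\log(1-e^{-2a_iy})$ or $-2\log y$. Locally uniformly in $s$, it follows that
$$u_i=O(\log y),\qquad dA=O(y^{-2})\,dy\,d\vartheta,\qquad \partial^Iu_i=O(y^{-j}),\tag{4}$$
where $\partial^I$ is any derivative of positive order containing $j$ derivatives in $(y,\vartheta)$.

Now let the base be a disc. Call a smooth lift $W=\partial_s+v\partial_z$ of $\partial_s$ *adapted* if it is holomorphic near the marked sections and tangent to them. We may then choose $z$ so that $v=0$ near these sections. Put
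$$\mu=v_{\bar z},\qquad\tau=\varphi_s+v\varphi_z+v_z,\qquad\beta=\varphi_{s\bar z}+v\varphi_{z\bar z}.$$
Then $\mu$ is a compactly supported Beltrami differential representing the Kodaira–Spencer class, $\tau$ is a function, and $\beta\,d\bar z$ is a $(0,1)$-form on the fibre.

**Proposition 2.** *We have $\omega(a)=2\pi^2\,\pi_*(dd^c\varphi)^2$. On the disc, for every adapted lift,*
$$\omega(a)=\Big(\int(|\mu|^2-|\tau|^2)\,dA-2\int|\beta|^2d^2z\Big)\,i\,ds\wedge d\bar s.\tag{5}$$

*Proof.* We show that both forms equal the right side of (5).

*The fibre integral.* The area of the fibres is constant. Differentiating it along $W$ and then along $\overline W$, as (4) permits, gives
$$\int(\overline W\tau+|\tau|^2)\,dA=0.$$
Put $c=\partial\bar\partial\varphi(W,\overline W)$. Since $(\overline Wv)_z=\overline W(v_z)+|\mu|^2$, we have
$$\overline W\tau=c-|\mu|^2+e^{-\varphi}(e^\varphi\,\overline Wv)_z .$$
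The last term is the divergence of the compactly supported vector field $(\overline Wv)\partial_z$. Hence $\int c\,dA=\int(|\mu|^2-|\tau|^2)\,dA$. Moreover,
$$\varphi_{s\bar s}\varphi_{z\bar z}-|\varphi_{s\bar z}|^2=\tfrac12ce^\varphi-|\beta|^2 .$$
Integrating over the fibre shows that $2\pi^2\pi_*(dd^c\varphi)^2$ is the right side of (5).

*The Goldman form.* On the punctured family consider the $PSU(1,1)$-connection
$$\mathbb A=\begin{pmatrix}\varpi&\epsilon/2\\ \bar\epsilon/2&-\varpi\end{pmatrix},\qquad\varpi=\tfrac14(\partial\varphi-\bar\partial\varphi),\qquad\epsilon=e^{\varphi/2}(dz-v\,ds).$$
On each fibre it is the flat connection of the hyperbolic structure. Its curvature $\mathbb F$ has entries
$$\mathbb F_{11}=-\tfrac12\partial\bar\partial\varphi+\tfrac14\epsilon\wedge\bar\epsilon,\qquad\mathbb F_{12}=\overline{\mathbb F_{21}}=\tfrac12e^{\varphi/2}\big(\partial\varphi\wedge(dz-v\,ds)-dv\wedge ds\big).$$
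By Cartan's formula, the derivatives of the holonomy are represented by the fibre restrictions of $\iota_W\mathbb F$ and $\iota_{\overline W}\mathbb F$. These are
$$\alpha_W=\frac12\begin{pmatrix}-\beta\,d\bar z&e^{\varphi/2}(\tau\,dz+\mu\,d\bar z)\\0&\beta\,d\bar z\end{pmatrix},\qquad\alpha_{\overline W}=\frac12\begin{pmatrix}\bar\beta\,dz&0\\e^{\varphi/2}(\bar\tau\,d\bar z+\bar\mu\,dz)&-\bar\beta\,dz\end{pmatrix}.$$

These representatives are not compactly supported, so we check that they compute the pairing. Work near $x_i$ in the coordinate $\log z$. By (4), both forms are $O(1/y)$. By Lemma 1, the fibre connection is obtained from the flat model connection by pulling back under $\zeta$ and applying a smooth diagonal gauge transformation. The model connection has bounded coefficients. The $s$-derivatives of $\log\zeta$ and of the gauge transformation are bounded, and so are $\mathbb A(W)$ and $\mathbb A(\overline W)$. Hence each representative equals $d_{\mathbb A}\xi$ near $x_i$, with $\xi$ bounded. Subtracting $d_{\mathbb A}$ of a cutoff of $\xi$ makes it compactly supported. This changes the pairing only by limits of boundary terms $\oint\operatorname{tr}(\xi\alpha')=O(1/y)$, which vanish.

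For two tangent vectors of type $(1,0)$ we have $\operatorname{tr}(\alpha_W\wedge\alpha_{W'})=0$. So $\omega(a)$ has type $(1,1)$. Finally,
$$\operatorname{tr}(\alpha_W\wedge\alpha_{\overline W})=\tfrac14\big(2|\beta|^2+e^\varphi(|\tau|^2-|\mu|^2)\big)\,dz\wedge d\bar z,$$
which gives (5). ∎

For $a\in[0,1)^n$, this fibre integral is the usual Weil–Petersson Kähler form [W2, ST].

**Corollary 3.** *For all $a\in\Delta$, we have $\omega(a)\le\omega(0)$.*

*Proof.* Let $dA_0$ be the area form of the complete hyperbolic metric on $X^\circ$. Schwarz's lemma gives $dA\le dA_0$. So the coefficient in (5) is at most $\int|\mu|^2dA_0$.

Every smooth compactly supported $\mu$ in the Kodaira–Spencer class comes from an adapted lift. Indeed, two such differentials differ by $\bar\partial$ of a vector field that vanishes at the $x_i$ and is holomorphic near them. We can extend this field to the family and add it to $W$.

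The class is cut out by finitely many $L^2(dA_0)$-continuous linear conditions. Therefore such $\mu$ approximate the harmonic representative $\mu_0$ in $L^2(dA_0)$. Since $\omega(0)=(\int|\mu_0|^2dA_0)\,i\,ds\wedge d\bar s$, the claim follows. ∎

## 3. Growth of the potential

### An obstacle problem on graphs

Take a connected graph with oriented edges, lengths $\ell_e>0$, and real vertex weights $\delta_v$ of positive sum. Write $|\ell|=\sum\ell_e$, and let $e^+,e^-$ be the head and tail of $e$. For a flow $b\in\mathbb R^E$, put
$$r_v(b)=\delta_v+\sum_{e^+=v}b_e-\sum_{e^-=v}b_e .$$
Call $b$ *admissible* if all $r_v(b)\ge0$, and define
$$\mathcal E(\delta,\ell)=\min_{b\text{ admissible}}\tfrac12\sum\ell_eb_e^2 .$$
For a function $N$ on the vertices, let $(\nabla N)_e=(N_{e^+}-N_{e^-})/\ell_e$.

**Lemma 4.**

1. *There is a unique $N\ge0$ such that $\nabla N$ is admissible and $N_vr_v(\nabla N)=0$ for all $v$. It is the smallest nonnegative function with admissible gradient.*
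2. *We have $\mathcal E=\frac12\sum\ell_e(\nabla N)_e^2=-\sum\delta_vN_v-\frac12\sum\ell_e(\nabla N)_e^2$, and $\partial\mathcal E/\partial\delta_v=-N_v$.*
3. *We have $|(\nabla N)_e|\le\sum|\delta_v|$. The function $N(\delta,\ell)$ is homogeneous of degree one in each argument and extends continuously to $\ell\ge0$.*

*Proof.* The concave function $\Phi(N)=-\sum\delta_vN_v-\frac12\sum\ell_e(\nabla N)_e^2$ tends to $-\infty$ at infinity in $\{N\ge0\}$. It is strictly concave transversally to the constants, and any maximizer has $\min N=0$. So the maximizer is unique. The conditions in (1) are its first-order conditions.

Suppose that $N'\ge0$ has admissible gradient and $\max(N-N')>0$. At a maximum point $v$ we have $r_v(\nabla N)=0\le r_v(\nabla N')$. This forces all neighbours of $v$ to be maximum points. Then $N>0$ everywhere, a contradiction. This proves (1).

For $N'\ge0$ and admissible $b$, summation by parts gives $-\sum\delta_vN'_v\le\sum\ell_eb_e(\nabla N')_e$. Hence $\Phi(N')\le\frac12\sum\ell_eb_e^2$, with equality for $(N',b)=(N,\nabla N)$. So $\mathcal E=\max\Phi$, and uniqueness of the maximizer gives the derivative in (2).

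For $t\ge0$, sum the equations $r_v=0$ over $S=\{N>t\}$. This gives $\sum_{\partial S}|(\nabla N)_e|=-\sum_S\delta_v$, and hence the bound in (3). Homogeneity is clear. The conditions on the pair $(N,b)$, written with $N_{e^+}-N_{e^-}=\ell_eb_e$, pass to limits. For $\ell\ge0$ they still determine $N$, by (1) applied to the graph with its edges of length zero contracted. Continuity follows by compactness. ∎

For a stable graph $\Gamma$ with weights $\delta_v(a)$, write $\mathcal E_\Gamma(a,\ell)$ for the energy, and $N_i(a,\ell)$ for the value of $N$ at the vertex carrying leg $i$. Then
$$\mathcal E_\Gamma(0,\ell)=0,\qquad\partial\mathcal E_\Gamma/\partial a_i=N_i.\tag{6}$$

### The potential

Near a point of $\overline M$ with graph $\Gamma$, the universal curve has local equations $z_ez_e'=t_e$ at the nodes. Put $\ell_e=-\log|t_e|^2$.

**Proposition 5.** *There are a smooth closed $(1,1)$-form $\eta_0$ on $\overline M$ in the class $\frac12(\kappa_1-\sum a_i^2\psi_i)$ and a smooth function $F$ on $M$ such that*
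$$\omega(a)/4\pi^2=\eta_0+dd^cF .$$
*Near each boundary point, $F=\mathcal E_\Gamma(a,\ell)+O(\log(2+|\ell|))$.*

*Proof.* **Step 1: a Liouville action.** Choose smooth Hermitian metrics on $\omega_{\log}$ and on the bundles $\mathcal O(x_i)$ over the compactified universal curve. Let $\theta$ be the resulting Chern form of $\omega_{\log}(-\sum a_ix_i)$. For a local frame $\sigma$ of $\omega_{\log}$, define the fibrewise area form
$$\nu=\frac{i\,\sigma\wedge\bar\sigma}{\|\sigma\|^2}\prod_i\|1_{x_i}\|^{2a_i}.$$
Write $dA/2\pi=e^u\nu$. Then $dd^c\varphi=\theta+dd^cu$ on the punctured family, and $\theta+dd^cu=e^u\nu$ on each fibre. Near $x_i$, the function $u-u_i$ is smooth, so $u$ satisfies (4). On a fibre, define
$$J(f)=\int_X\Big(f\theta-\tfrac12df\wedge d^cf-e^f\nu\Big).$$

Put $\Psi=u\theta-\frac12du\wedge d^cu$, so that $2dd^c\Psi=(\theta+dd^cu)^2-\theta^2$. By (4), the components of $\Psi$, $d^c\Psi$ and $dd^c\Psi$ with $j\ge1$ cylinder directions are $O(y^{-j})$. So their fibre integrals converge locally uniformly, and the boundary terms at the punctures tend to zero. Thus $dd^c\pi_*\Psi=\pi_*dd^c\Psi$. As $\int e^u\nu$ is constant, Proposition 2 gives
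$$\omega(a)/4\pi^2=\tfrac12\pi_*\theta^2+dd^cJ(u).\tag{7}$$

**Step 2: changing the reference metrics.** Replacing $(\theta,\nu)$ by $(\theta',\nu')=(\theta+dd^ch,e^h\nu)$ changes $J(u)$ by $-\frac12\pi_*(h(\theta+\theta'))$. It changes $\frac12\pi_*\theta^2$ by minus $dd^c$ of the same function. For $h$ smooth, this function is locally bounded on $\overline M$, because the fibres have bounded area in a Kähler metric on the total space.

Near a boundary point we may therefore assume that $\|dz_e/z_e\|=\|1_{x_i}\|=1$ on a neighbourhood of each neck $\{|z_e|,|z_e'|\le1\}$. Then $\theta$ vanishes on the necks, so $\pi_*\theta^2$ is smooth.

It follows that the original current $\pi_*\theta^2$ has bounded local potentials on $\overline M$. Its class is $\kappa_1-\sum a_i^2\psi_i$. By the $\partial\bar\partial$-lemma, (7) takes the required form with $F=J(u)+O(1)$.

It remains to estimate $J(u)$ for the local reference metrics. Removing the necks leaves compact bordered surfaces $X_v$ that vary smoothly across the boundary of $\overline M$, and $\int_{X_v}\theta=\delta_v$. Let $N$ be as in Lemma 4, and put $b=\nabla N$.

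**Step 3: lower bound.** Extend $N$ to the fibre, constant on each $X_v$ and linear in $\log|z_e|$ on the necks. Then $\int dN\wedge d^cN=\sum\ell_eb_e^2$. Let $f_0$ be a fixed function supported near the cusps and equal to $-2\log y$ far out in each cusp. Put
$$f=-N+f_0-\log(2+|\ell|).$$
Since $N\ge0$ and the necks have $\nu$-area $O(|\ell|)$, we have $\int e^f\nu=O(1)$.

The functional $J$ is concave, and $u$ solves its Euler–Lagrange equation. The boundary terms in the variation along $f-u$ are $O(y^{-1}\log y)$. Hence
$$J(u)\ge J(f)=-\sum\delta_vN_v-\tfrac12\sum\ell_eb_e^2+O(\log(2+|\ell|))=\mathcal E_\Gamma+O(\log(2+|\ell|)).$$

**Step 4: upper bound.** Fix smooth nonnegative $2$-forms $\sigma_v$ of integral $1$, supported in the interior of $X_v$ away from the marked points. Put $\mathfrak m=\sum r_v(b)\sigma_v$. As $b$ is bounded, $0\le\mathfrak m\le C\nu$. Therefore
$$\int(u\,\mathfrak m-e^u\nu)\le\int(u-e^u/C)\,\mathfrak m\le C'.$$

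We have $\int_{X_v}(\theta-\mathfrak m)=\delta_v-r_v(b)$. So there is a smooth $1$-form $\alpha$ with $d\alpha=\theta-\mathfrak m$ that equals $\pm b_e\,d\vartheta/2\pi$ on neck $e$ and is uniformly bounded on the $X_v$. To construct it, extend the forms on the necks by cutoffs. The remaining $2$-form on each $X_v$ has compact support and integral zero, and it has a uniformly bounded, compactly supported primitive.

Integration by parts now gives
$$\int u(\theta-\mathfrak m)-\tfrac12\int du\wedge d^cu=-\int du\wedge\alpha-\frac1{8\pi}\|du\|_{L^2}^2\le2\pi\|\alpha\|_{L^2}^2=\tfrac12\sum\ell_eb_e^2+O(1).$$
Hence $J(u)\le\mathcal E_\Gamma+O(1)$. ∎

In general $\mathcal E_\Gamma$ is not piecewise linear in $\ell$. In the example of §1 with $1<x<2$, the two-edge graph with leg $5$ at the middle vertex has
$$\mathcal E_\Gamma=\frac{(x-1)^2\,\ell_1\ell_2}{2(\ell_1+\ell_2)}.$$
For this reason we work on all birational models at once.

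## 4. An intersection estimate

This section adapts the comparison argument for non-pluripolar products [BEGZ]; compare also [BBHJ].

Fix a smooth projective variety $Y$ with a generically finite surjection onto $\overline M$. We pull everything back to $Y$, which multiplies integrals by the degree. Let $Y^\circ$ be the preimage of $M$, and let $B$ be the pullback of the boundary divisor.

Choose a smooth metric on $\mathcal O(B)$ such that $\lambda=-\log\|1_B\|^2\ge1$. Locally $\lambda=|\ell|+O(1)$, and $\gamma=dd^c\lambda$ extends smoothly to $Y$. Let $A$ denote both a sufficiently ample line bundle and a Kähler form in its class, with $\pm\gamma\le A$.

The *mass* of a positive $(p,p)$-form $R$ on $Y^\circ$ is $\|R\|=\int R\wedge A^{D-p}$. In what follows, $R$ is smooth, closed, positive and of finite mass. The letter $\eta$ denotes a smooth closed real form on $Y$ of the appropriate degree $2j$. Call $\eta$ *good* if its $(j,j)$-part is strongly positive. Every $\eta$ is the difference of the good forms $\eta+CA^j$ and $CA^j$.

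**Lemma 6.** *Let $T,T'$ be smooth closed semipositive $(1,1)$-forms on $Y^\circ$ with $\|T'\wedge R\|<\infty$. Suppose that $T-T'=dd^cU$ and $U\le\varepsilon\lambda+O(1)$, where $\varepsilon\ge0$. Then for good $\eta$,*
$$\int T\wedge R\wedge\eta\le\int(T'+\varepsilon\gamma)\wedge R\wedge\eta .$$

*Proof.* Take $\varepsilon'>\varepsilon$. Choose a smooth convex function $h$ that is constant on $(-\infty,-1]$ and satisfies $h(t)=t$ for $t\ge0$. For $L\in\mathbb R$, put
$$S_L=T'+\varepsilon'A+dd^c\,h(U-\varepsilon'\lambda+L).$$
Then
$$S_L\ge(1-h')(T'+\varepsilon'A)+h'\,(T+\varepsilon'(A-\gamma))\ge0.$$
The function $h(U-\varepsilon'\lambda+L)$ is constant near $B$. By Stokes' theorem,
$$\int S_L\wedge R\wedge\eta=\int(T'+\varepsilon'A)\wedge R\wedge\eta.$$
On any compact subset of $Y^\circ$, we have $S_L=T+\varepsilon'(A-\gamma)$ for large $L$. Apply Fatou's lemma and let $\varepsilon'\to\varepsilon$. ∎

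Let $\mathcal D$ be the space of differences $T=T_+-T_-$ of smooth closed semipositive $(1,1)$-forms of finite mass on $Y^\circ$. Define
$$\|T\|=\inf(\|T_+\|+\|T_-\|),\qquad|T|_B=\inf\{\varepsilon:\ T=dd^cU,\ |U|\le\varepsilon\lambda+O(1)\}.$$

**Lemma 7.** *For $T_1,\dots,T_j\in\mathcal D$, the integral $I=\int T_1\wedge\dots\wedge T_j\wedge R\wedge\eta$ converges absolutely, and*
$$|I|\le C_\eta\|R\|\prod_{i\ge1}\|T_i\|,\qquad|I|\le C_\eta\|R\|\,|T_1|_B\prod_{i\ge2}\|T_i\|.\tag{8}$$

*Proof.* Let $T\ge0$ be closed of finite mass. By the Skoda–El Mir theorem [De, III.2], it extends to a closed positive current on $Y$ of the same mass. So $T=T_0+dd^cU$, where $T_0$ is harmonic, $\pm T_0\le cA$ with $c=C\|T\|$, and $U$ is bounded above. Apply Lemma 6 to $T+cA-T_0$ and $cA$, with $\varepsilon=0$. This gives $\|T\wedge R\|\le C\|T\|\|R\|$. Induction and multilinearity give convergence and the first bound.

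For the second bound, we may assume that $T_2,\dots,T_j\ge0$ and absorb them into $R$. Then apply Lemma 6 in both directions to a decomposition $T_1=T_+-T_-$. ∎

By (8), adding $dd^c$ of a bounded function to some $T_i$, within $\mathcal D$, does not change $I$. From now on we take $\mathcal D$ modulo such forms, with the quotient seminorm. The estimates (8) remain valid.

A *model* is a smooth projective variety $Y'\to Y$ mapping isomorphically over $Y^\circ$. An *arc* is a germ of a smooth algebraic curve mapping to a model, with generic point in $Y^\circ$. An arc has a dual graph and lengths $\ell_e=\operatorname{ord}t_e$, and $\operatorname{ord}B=|\ell|$. We use three facts.

- A real $(1,1)$-class on a model defines an element of $\mathcal D$, compatibly with pullback. For such elements the integrals above are the usual intersection numbers.
- A nef class $\rho$ satisfies $\|\rho\|\le\rho\cdot A^{D-1}$. To see this, add and subtract a small ample class.
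- Let $Z$ be a real divisor supported over $B$, with $|\operatorname{ord}Z|\le\varepsilon|\ell|$ on all arcs. Then $\varepsilon B\pm Z$ are effective. Since $Z$ is represented by $dd^c(-\log\|1_Z\|^2)$, we get $|Z|_B\le\varepsilon$.

## 5. Proof of Theorem A

The form $\omega(0)$ extends to a closed positive current on $\overline M$ [W1, W2], so it has finite mass on $Y^\circ$. For large $c$, the forms
$$T=\frac{\omega(0)-\omega(a)}{4\pi^2}+cA,\qquad T'=\frac{\omega(0)}{4\pi^2}-\eta_0+cA$$
are semipositive, the first by Corollary 3. Their difference is $-dd^cF$, and $F=O(\lambda)$. By Lemma 6, $T$ has finite mass. So $\omega(a)$ and
$$\Theta:=dd^cF=\omega(a)/4\pi^2-\eta_0$$
lie in $\mathcal D$. In particular, all powers of $\omega(a)$ are integrable.

### Approximation by monomial ideals

Put
$$K_\Gamma=\{p\in\mathbb R_{\ge0}^E:\chi_\Gamma(a,\sqrt{2p})=1\}.$$
This set is closed, convex, and stable under increasing coordinates. Gale's theorem [Ga] says that (1) holds exactly when there is an admissible flow whose absolute value on each edge $e$ is at most $b_e$. Hence
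$$\mathcal E_\Gamma(a,\ell)=\min_{p\in K_\Gamma}\langle p,\ell\rangle .$$

For a positive integer $q$, let $K^q_\Gamma$ be the convex hull of $K_\Gamma\cap q^{-1}\mathbb Z^E$. Let $\mathcal E^q_\Gamma$ be the corresponding minimum. Rounding coordinates up gives
$$\mathcal E_\Gamma\le\mathcal E_\Gamma^q\le\mathcal E_\Gamma+|\ell|/q.\tag{9}$$

Fix an integer $P\ge|a|^2/2$. Forgetting $p_e$ maps $K_\Gamma$ onto $K_{\Gamma/e}$. When $p_e\ge P$, membership in $K_\Gamma$ depends only on this projection. Both statements pass to $K_\Gamma^q$.

Consequently the monomials $t^{qp}$, for $p\in K_\Gamma\cap q^{-1}\mathbb Z^E\cap[0,P]^E$, generate a globally defined ideal sheaf on $\overline M$. On a model where its pullback becomes invertible, let $qG_q$ be its divisor. Then $G_q$ has potential $\mathcal E^q_\Gamma(\ell)+O(1)$, and it has order $\mathcal E^q_\Gamma(\ell)$ on arcs. Proposition 5 and (9) give
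$$|G_q-\Theta|_B\le1/q.\tag{10}$$

We claim that $\|G_q\|$ is bounded independently of $q$. Cover $Y$ by finitely many open sets, each relatively compact in a chart carrying the functions $t_e$. On each of them, the function $q^{-1}\log\sum_p|t^{qp}|^2$ is plurisubharmonic. There are at most $(qP+1)^{|E|}$ terms, so it equals $-\mathcal E_\Gamma^q(\ell)+O(1)$ uniformly in $q$. The $\mathcal E^q_\Gamma$ are uniformly Lipschitz and compatible with contraction. Hence these functions differ on overlaps by a constant bounded independently of $q$.

Add to each function a fixed smooth function that vanishes on the corresponding member of a smaller cover and is sufficiently negative near the edge of its domain. Take the regularized maximum [De, I.5.E]. We obtain a smooth function $g_q=-\mathcal E^q_\Gamma+O(1)$ on $Y^\circ$ with $dd^cg_q\ge-CA$, where $C$ is independent of $q$. Since $g_q$ is bounded above, Lemma 6 bounds the mass of $CA+dd^cg_q$ by that of $CA$. As $G_q=-dd^cg_q$ in $\mathcal D$, the claim follows.

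Factoring $\Theta^j-G_q^j$ and applying (8) and (10), we obtain
$$\int\Theta^j\wedge\eta=\lim_{q\to\infty}\int G_q^j\wedge\eta\quad\text{for every closed }\eta.\tag{11}$$

### Evaluation

By the projection formula, the right side of (11) can be computed on a smooth toroidal modification of $\overline M$. There $G_q$ is the divisor of the piecewise linear function $\mathcal E^q$. We use two standard facts; compare also Aluffi's formula for monomial ideals [Al].

**(a)** A collection of polynomials $f_\Gamma(\ell)$, compatible with contractions and automorphisms, defines a class on $\overline M$ [MPS, §5.5]. Write the part of $f_\Gamma$ divisible by $\prod\ell_e$ as $f_\Gamma^\circ\prod\ell_e$. Then this class is
$$\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\,\iota_{\Gamma*}\big(f^\circ_\Gamma\big|_{\ell_e=-\psi_e-\psi_e'}\big);$$
see [HMPPS, §6].

**(b)** Pushforward from a smooth subdivision is computed cone by cone by Brion's formula [PRSS, Proposition 76]. A piecewise polynomial $(f_\sigma)$ is sent to
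$$f_\Gamma=\prod_e\ell_e\sum_\sigma\frac{f_\sigma}{\prod_j\ell_{\sigma,j}} .$$
Here $\sigma$ runs over the maximal cones subdividing $\mathbb R_{\ge0}^E$, and the $\ell_{\sigma,j}$ are the integral coordinates of $\sigma$.

Apply (b), degree by degree, to $e^{-G_q}$. Then $f_\sigma=e^{-\langle p_\sigma,\ell\rangle}$, where $p_\sigma$ is the vertex of $K_\Gamma^q$ that minimizes on $\sigma$. Brion's formula for exponential integrals over polyhedra [Br] identifies the sum:
$$f_\Gamma=\prod_e\ell_e\int_{K^q_\Gamma}e^{-\langle p,\ell\rangle}dp .$$

Put $w^q_\Gamma=\sum_T(-1)^{|T|}\mathbf 1_{K^q_{\Gamma/T}}$. This function is supported in $[0,P]^E$, and Möbius inversion gives $\mathbf 1_{K^q_\Gamma}=\sum_Tw^q_{\Gamma/T}$. Since $\ell_e\int_0^\infty e^{-p_e\ell_e}dp_e=1$, the contribution of $T$ to $f_\Gamma$ is a power series independent of the $\ell_e$ with $e\in T$. Therefore
$$f_\Gamma^\circ=\int w_\Gamma^q(p)\,e^{-\langle p,\ell\rangle}dp .$$

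Every interior point of $K_\Gamma$ lies in $K^q_\Gamma$ for large $q$. So $w_\Gamma^q(p)\to w_\Gamma(a,\sqrt{2p})$ boundedly and almost everywhere. Insert this in (a), substitute $p_e=b_e^2/2$, and multiply by $e^{-\eta_0}$. By (11), formula (2) holds when paired with any closed form on $\overline M$. In particular the currents annihilate exact forms, so they are closed.

Formula (3) follows because $\kappa_1$ is additive over vertices. Finally, on the box $[0,2g-2+n]^E$, the function $w_\Gamma$ is a signed sum of indicators of polytopes defined by rational affine inequalities in $(a,b)$. Every inequality that is not automatic on $\Delta$ involves $b$. So the integrals are continuous and piecewise polynomial in $a$, with rational coefficients. ∎

## 6. Proof of Theorem B

Choose $a^*\in\Delta$ with all $a_i^*>a_i$. In this section $k$ is large, and all vectors $m/k$ lie in $\prod[0,a_i^*]$. Let $H_k=\pi_*\omega_{\log}^k$ on $Y$. The algebra $\bigoplus H_k$ is finitely generated, so we may assume that every $H_k\otimes A^k$ is globally generated.

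### Leading coefficients at the cone points

Let $e_i$ be the $i$th basis vector, and let $\mathcal L_i$ be the cotangent line at $x_i$. On a suitable model, $\mathcal V_{k,m+e_i}\subset\mathcal V_{k,m}$ extend to subbundles of $H_k$. Taking the leading coefficient at $x_i$ gives a map of line bundles
$$\mathcal V_{k,m}/\mathcal V_{k,m+e_i}\longrightarrow\mathcal L_i^{m_i}.$$
By Riemann–Roch it is an isomorphism over $Y^\circ$. Let $Z_{k,m,i}\ge0$ be its zero divisor.

**Lemma 8.** *Put $a'=(m+e_i-(1,\dots,1))/(k-1)$. On every arc,*
$$kN_i(m/k,\ell)\le\operatorname{ord}Z_{k,m,i}\le(k-1)N_i(a',\ell).$$
*Consequently, uniformly in $m$, $i$ and the arc,*
$$k^{-1}\operatorname{ord}Z_{k,m,i}=N_i(m/k,\ell)+o(1)|\ell|.\tag{12}$$

*Proof.* Let $\mathcal C$ be the minimal resolution of the stable curve over the arc. Its dual graph is obtained from $\Gamma$ by dividing each edge $e$ into $\ell_e$ unit edges. The new vertices have weight zero, and the solution in Lemma 4 extends to them linearly.

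Put $L=\omega_{\log}^k(-\sum m_jx_j)$. The pullback of $\mathcal V_{k,m}$ to the arc is $H^0(\mathcal C,L)$, since both are saturated submodules of the pullback of $H_k$ with the same generic fibre. So $\operatorname{ord}Z_{k,m,i}$ is the least vanishing order of $\sigma|_{x_i}$ among $\sigma\in H^0(\mathcal C,L)$.

Identify vertical divisors with functions $N'$ on the vertices. The degree of $L-N'$ on the component $v$ is then $r_v(\nabla N')$, computed with the weights $k\delta_v(m/k)$. If $N'$ is the vertical part of $\operatorname{div}\sigma$, these degrees are nonnegative. Lemma 4(1) gives the lower bound.

For the upper bound, write $L(-x_i)=K_{\mathcal C}+L'$. The degrees of $L'$ on the components are $(k-1)\delta_v(a')$. Put $N'=(k-1)N(a',\ell)$, a rational vertical divisor. Then $L'-N'$ is relatively nef and big, and the special fibre has normal crossings. Relative Kawamata–Viehweg vanishing gives
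$$H^1\big(\mathcal C,L(-x_i-\lfloor N'\rfloor)\big)=0.$$
So a generator of $L(-\lfloor N'\rfloor)|_{x_i}$ lifts to $\mathcal C$. This gives the upper bound.

Formula (12) follows from the continuity and homogeneity in Lemma 4(3). ∎

Now let $m=m(k)$. Join $0$ to $m$ by unit steps $m^{l+1}=m^l+e_{i(l)}$, for $0\le l<|m|=O(k)$. Work on a model where the whole flag extends. The bundle $Q=H_k/\mathcal V_{k,m}$ has Chern roots
$$\rho_l=m^l_{i(l)}\psi_{i(l)}-Z_l,\qquad Z_l=Z_{k,m^l,i(l)}.$$

### The first Chern class

Every quotient of $H_k\otimes A^k$ is globally generated. So $\rho_0+\dots+\rho_{l-1}+lkA$ is nef. Its degree is $O(k^2)$, because the $Z_l$ are effective. Hence
$$\|c_1(Q)\|=O(k^2),\qquad\|\rho_l\|=O(k^2)\ \text{ uniformly in }l.\tag{13}$$

Sum (12) along the path and use (6). On all arcs,
$$k^{-2}\operatorname{ord}\sum Z_l=\mathcal E_\Gamma(a,\ell)+o(1)|\ell| .$$
Comparing with $G_q$ by (9) and (10), and then letting $q\to\infty$, gives $|k^{-2}\sum Z_l-\Theta|_B\to0$. Since $c_1(Q)=\sum\binom{m_i}2\psi_i-\sum Z_l$, estimates (8) and (13) yield
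$$k^{-2j}\int c_1(Q)^j\,\eta\longrightarrow\int\Big(\tfrac12\sum a_i^2\psi_i-\Theta\Big)^j\eta.\tag{14}$$

### The higher Chern classes

We show that $c_j(Q)$ is asymptotic to $c_1(Q)^j/j!$. This needs two estimates.

*First estimate: $c_j(Q)$ is a difference of classes of closed positive forms of mass $O(k^{2j})$.*

The bundle $Q'=Q\otimes A^k$ is pulled back from the universal quotient on a Grassmannian. There $c_j$ and $c_1^j-c_j$ are effective, by Pieri's rule. Averaging cycles over the unitary group represents them by smooth positive forms. So $c_j(Q')$ has a positive representative of mass at most $c_1(Q')^jA^{D-j}$. This is $O(k^{2j})$ by (8) and (13). The estimate follows from
$$c_j(Q)=\sum_i\binom{|m|-i}{j-i}(-kA)^{j-i}c_i(Q').$$

*Second estimate: uniformly in $l$, in $R$, and in $T_1,\dots,T_h\in\mathcal D$,*
$$\Big|\int\rho_l^2\,T_1\cdots T_h\,R\,\eta\Big|\le o(k^3)\,\|R\|\prod\|T_i\|.\tag{15}$$

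Fix $\varepsilon>0$. By (12) and uniform continuity of $N$, we can fix $k_0$ with the following property. For all large $k$ and all $l$, one of the finitely many divisors $Z'=k_0^{-1}Z_{k_0,m',i}$ satisfies $|kZ'-Z_l|_B\le\varepsilon k$. Write
$$\rho_l=k\rho'+\rho'',\qquad\rho'=k^{-1}m^l_{i(l)}\psi_{i(l)}-Z',\qquad\rho''=kZ'-Z_l .$$
Then $\|\rho'\|\le C_\varepsilon$ and $|\rho''|_B\le\varepsilon k$. In the identity
$$\rho_l^2=\rho''\rho_l+k\rho''\rho'+k^2\rho'^2,$$
apply the second bound of (8) to the first two terms, and the first bound to the last term. By (13), the resulting factor is at most $C\varepsilon k^3+C'_\varepsilon k^2$. This proves (15).

Now use Newton's identity
$$j\,c_j(Q)=c_{j-1}(Q)c_1(Q)+\sum_{i=2}^j(-1)^{i-1}c_{j-i}(Q)\sum_l\rho_l^i .$$
Multiply it by $c_1(Q)^h\eta$ and integrate. By the two estimates and (13), the term with index $i\ge2$ is
$$O(k)\cdot o(k^3)\cdot O(k^{2(i-2)})\cdot O(k^{2(j-i)})\cdot O(k^{2h})=o(k^{2(j+h)}).$$
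Iterating gives
$$\int c_j(Q)\,\eta=\frac1{j!}\int c_1(Q)^j\,\eta+o(k^{2j}).\tag{16}$$

### Conclusion

The projective bundle of the extended $\mathcal V_{k,m}$ maps onto Sauvaget's closure, with the same degree as $Y\to\overline M$. So, after division by this degree, $\sum_js_j(k,m)$ is the pushforward of
$$c(\mathcal V_{k,m})^{-1}=c(H_k)^{-1}c(Q).$$

Grothendieck–Riemann–Roch gives $c_1(H_k)=\frac12k^2\kappa_1+O(k)$ and $\operatorname{ch}_i(H_k)=O(k^{i+1})$ in the finite-dimensional space $H^*(Y)$. Since $i+1<2i$ for $i\ge2$, the degree $j$ part of $c(H_k)^{-1}$ is
$$k^{2j}\,\frac{(-\kappa_1/2)^j}{j!}+o(k^{2j}).$$
Combine this with (14) and (16). Paired with any closed form, $k^{-2j}s_j(k,m)$ converges to
$$\frac1{j!}\Big(-\tfrac12\kappa_1+\tfrac12\sum a_i^2\psi_i-\Theta\Big)^j=\frac1{j!}\Big(-\frac{\omega(a)}{4\pi^2}\Big)^j .$$
Poincaré duality on $\overline M$ completes the proof. ∎

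## References

- [Al] P. Aluffi, *Segre classes as integrals over polytopes*, J. Eur. Math. Soc. 18 (2016).
- [AMN] L. Anagnostou, S. Mullane, P. Norbury, *Weil–Petersson volumes, stability conditions and wall-crossing*, arXiv:2310.13281.
- [AN] L. Anagnostou, P. Norbury, *Volumes of moduli spaces of hyperbolic surfaces with cone points*, arXiv:2212.13701.
- [BBHJ] A. Botero, J. I. Burgos Gil, D. Holmes, R. de Jong, *Chern–Weil and Hilbert–Samuel formulae for singular Hermitian line bundles*, Doc. Math. 27 (2022).
- [BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).
- [Br] M. Brion, *Points entiers dans les polyèdres convexes*, Ann. Sci. École Norm. Sup. 21 (1988).
- [CM] D. Chen, S. Mullane, *A tale of two volumes of moduli spaces: Weil–Petersson and Masur–Veech*, arXiv:2603.07318.
- [De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.
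- [DN] N. Do, P. Norbury, *Weil–Petersson volumes and cone surfaces*, Geom. Dedicata 141 (2009).
- [ET] L. Eberhardt, G. Turiaci, *2D dilaton gravity and the Weil–Petersson volumes with conical defects*, arXiv:2304.14948.
- [FSX] Y. Feng, Y. Shi, B. Xu, *Isolated singularities of conformal hyperbolic metrics*, Chinese J. Contemp. Math. 40 (2019).
- [Ga] D. Gale, *A theorem on flows in networks*, Pacific J. Math. 7 (1957).
- [Go] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).
- [He] M. Heins, *On a class of conformal metrics*, Nagoya Math. J. 21 (1962).
- [HMPPS] D. Holmes, S. Molcho, R. Pandharipande, A. Pixton, J. Schmitt, *Logarithmic double ramification cycles*, arXiv:2207.06778.
- [Mi] M. Mirzakhani, *Weil–Petersson volumes and intersection theory on the moduli space of curves*, J. Amer. Math. Soc. 20 (2007).
- [MPS] S. Molcho, R. Pandharipande, J. Schmitt, *The Hodge bundle, the universal 0-section, and the log Chow ring of the moduli space of curves*, arXiv:2101.08824.
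- [PRSS] R. Pandharipande, D. Ranganathan, J. Schmitt, P. Spelier, *Logarithmic tautological rings of the moduli spaces of curves*, arXiv:2410.22546.
- [Sa] A. Sauvaget, *A flat perspective on moduli spaces of hyperbolic surfaces*, arXiv:2405.10869.
- [ST] G. Schumacher, S. Trapani, *Weil–Petersson geometry for families of hyperbolic conical Riemann surfaces*, Michigan Math. J. 60 (2011).
- [TWZ] S. P. Tan, Y. L. Wong, Y. Zhang, *Generalizations of McShane's identity to hyperbolic cone-surfaces*, J. Differential Geom. 72 (2006).
- [TZ] L. Takhtajan, P. Zograf, *Local index theorem for orbifold Riemann surfaces*, Lett. Math. Phys. 109 (2019).
- [W1] S. Wolpert, *On the Weil–Petersson geometry of the moduli space of curves*, Amer. J. Math. 107 (1985).
- [W2] S. Wolpert, *The hyperbolic metric and the geometry of the universal curve*, J. Differential Geom. 31 (1990).
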